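# Carleson's theorem on the integers for polynomial phases and nilsequences

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the discrete polynomial Carleson operator, with the supremum over all real polynomials of bounded degree, is bounded on $\ell^p(\mathbb Z^n)$ for $1<p<\infty$. This was open even for quadratic polynomials on $\mathbb Z$. We prove the same with polynomial phases replaced by nilsequences of any step. The estimates hold in $r$-variation for every $r>2$, with weak-type norm $O(1/(p-1))$. They yield a Wiener–Wintner theorem for the ergodic Hilbert transform with polynomial and nilsequence weights.

## 1. Introduction

Write $e(t)=e^{2\pi i t}$. The basic example of the operators studied here is
$$\sup_{\deg P\le d}\Big|\sum_{y\neq0}f(x-y)\frac{e(P(y))}{y}\Big|,\qquad x\in\mathbb Z. \tag{1.1}$$

### Previous results

For $d=1$, the boundedness of (1.1) is equivalent to the Carleson–Hunt theorem. The Euclidean analogue for general $d$ was proved by Lie [Li], and in higher dimensions by Zorin-Kranich [Z1]. Becker, Jamneshan and Thiele [BJT] proved variational bounds for its truncations.

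On the integers, the known results for $d\ge2$ exclude linear terms.

- Krause and Roos [KR1, KR2] treated the phases $\lambda|y|^{2d}$, answering a question of Pierce. Guo and Zorin-Kranich [GZ] obtained the $\ell^2$ major arc estimate from a variable coefficient version of Bourgain's multi-frequency lemma [Bo].
- Krause [K1] treated all polynomials without linear terms.
- Chen and Wan [CW] proved variational estimates for discrete operators of this Stein–Wainger type.

The quadratic Carleson theorem on $\mathbb Z$ is recorded as open in the introduction of [BJT], which also asks about extending its results to lattices.

The Wiener–Wintner theorem for averages holds with polynomial weights [Les] and nilsequence weights [HK]. Its singular integral version was known for linear phases [LT, OSTTW], and for polynomial phases along flows [BJT]. Zorin-Kranich [Z2, §1.3] asked whether polynomial phases are allowed in the singular version.

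There are two obstacles. First, (1.1) is invariant under polynomial modulations of $f$, so the circle method has no fixed major arcs to work with. Second, phases such as $e(y^2/3)$ oscillate rapidly but have nonzero mean. Hence the van der Corput estimate underlying the Euclidean proofs fails.

### Results

Let $K\in C^1(\mathbb R^n\setminus\{0\})$ satisfy
$$|K(x)|\le|x|^{-n},\qquad|\nabla K(x)|\le|x|^{-n-1},\qquad\Big|\int_{R<|x|<R'}K\Big|\le1\quad(0<R<R').\tag{1.2}$$
Call $K$ *cancellative* if all these integrals vanish. For $R\ge1$ and $y\in\mathbb Z^n$, let $K_R(y)=K(y)1_{0<|y|\le R}$. Let $\mu_R$ be the uniform probability measure on $\{y\in\mathbb Z^n:|y|\le R\}$. For $a:\mathbb Z^n\to\mathbb C$ put
$$T^a_Rf(x)=\sum_yK_R(y)a(y)f(x-y),\qquad A^a_Rf(x)=\sum_y\mu_R(y)a(y)f(x-y).$$
The $r$-variation is $V^r_R(u_R)=\sup_{R_0<R_1<\cdots}\big(\sum_i|u_{R_i}-u_{R_{i-1}}|^r\big)^{1/r}$. For a family $\mathcal A$ of functions, consider the operators
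$$\sup_{a\in\mathcal A}\sup_R|T_R^af|,\qquad\sup_{a\in\mathcal A}V^r_R(A^a_Rf),\qquad\sup_{a\in\mathcal A}V^r_R(T^a_Rf),$$
the last one only for cancellative $K$. We call $\mathcal A$ a *Carleson family* if, for every $r>2$ and uniformly in $K$, these three operators

- are bounded on $\ell^p(\mathbb Z^n)$ for $1<p<\infty$, and
- have $\ell^p\to\ell^{p,\infty}$ norm $O(1/(p-1))$ for $1<p\le2$.

**Theorem A.** *For all $n,d\ge1$, the set $\{e(P):P\in\mathbb R[y_1,\dots,y_n],\ \deg P\le d\}$ is a Carleson family.*

Let $G$ be a connected, simply connected nilpotent Lie group with a lattice $\Gamma$. Fix a Riemannian metric on $G/\Gamma$. Let $\mathrm{Poly}_d(G)$ be the set of maps $g:\mathbb Z^n\to G$ such that $\log g$ is a polynomial of degree at most $d$.

**Theorem B.** *If $\varphi:G/\Gamma\to\mathbb C$ is bounded by $1$ and $1$-Lipschitz, then*
$$\{y\mapsto\varphi(g(y)\Gamma):g\in\mathrm{Poly}_d(G)\}$$
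*is a Carleson family, with bounds independent of $\varphi$. For $k$ large in terms of $\dim G$, the union of such families over all $\varphi$ in the unit ball of $C^k(G/\Gamma)$ is also a Carleson family.*

**Corollary C.** *Let $(\tau^y)_{y\in\mathbb Z^n}$ be a measure-preserving action on a $\sigma$-finite space $X$. Let $f\in L^p(X)$, $1<p<\infty$, and let $K$ be cancellative. For $x$ outside one null set, the limits*
$$\lim_{R\to\infty}\sum_yK_R(y)\varphi(g(y)\Gamma)f(\tau^yx),\qquad\lim_{R\to\infty}\sum_y\mu_R(y)\varphi(g(y)\Gamma)f(\tau^yx)$$
*exist for every $G/\Gamma$, every smooth $\varphi$ and every polynomial $g$. In particular, for $n=1$, the sums $\sum_{0<|y|\le R}e(P(y))f(\tau^yx)/y$ converge for all real polynomials $P$ simultaneously.*

For averages on $\sigma$-finite spaces, Krause [K2] proved convergence for phases that are linear or vanish to second order at $0$.

**Corollary D.** *The Euclidean operator*
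$$\sup_{\deg P\le d}\ \sup_{R<R'}\Big|\int_{R<|y|\le R'}f(x-y)K(y)e(P(y))\,dy\Big|$$
*has $L^p\to L^{p,\infty}$ norm $O_{n,d}(1/(p-1))$ for $1<p\le2$.*

For the classical Carleson operator this rate is due to Di Plinio and Fragkos [DF].

### Method

For each accuracy $\sigma$ we construct a *dictionary* of about $\sigma^{-C}$ functions, depending on $f$. At all but $O(\log(1/\sigma))$ scales, each $a\in\mathcal A$ acts on $f$ like a dictionary entry, up to an error $\sigma$. The entry changes only $O(1)$ times.

For a single function, the scales at which it is weakly $\sigma$-small contribute $O(\sigma^c)$, with exponential tails. A union bound over the dictionary therefore costs $\sigma^c\log(1/\sigma)$. This is summable over dyadic $\sigma$.

This architecture descends from Carleson's original proof [Ca], which also combines greedy selection on nested intervals with exponential estimates. Chaining is the mechanism of the multi-frequency lemmas in [Bo, GZ]. The treatment of variation follows [CJRW, JSW], and the factorization in Section 6 adapts that of Green and Tao [GT].

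The external inputs for Theorem A are the Hardy–Littlewood maximal theorem, Lépingle's inequality and Weyl's inequality. Carleson's theorem is not used. Theorem B also uses the quantitative Leibman theorem of [GT].

## 2. An abstract theorem

### Notation

Dyadic cubes are subsets of $\mathbb Z^n$ with side $\ell(I)=2^{k(I)}\ge1$. In particular, points are dyadic cubes. The dyadic cube of side $2^k$ containing $x$ is $I_k(x)$. The union of $I$ and its neighbours of the same size is $3I$, and $I^*$ is the convex hull of $3I$ in $\mathbb R^n$.

We write $\mathbb E_J$ for the average over $J$, and $\mathbb E_j$ for the conditional expectation on cubes of side $2^j$. Put $\Delta_j=\mathbb E_{j-1}-\mathbb E_j$ for $j\ge1$, and $\Delta_j=0$ for $j\le0$. Let $p'=p/(p-1)$ and
$$\langle F\rangle_{p,I}=\Big(\frac1{|I|}\sum_{3I}|F|^p\Big)^{1/p},\qquad\mathcal M_pF(x)=\sup_k\langle F\rangle_{p,I_k(x)}.$$
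The weak size of $F$ near $I$ is
$$\|F\|_I=\frac1{|I|}\max\Big\{\Big|\sum_JF\Big|:J\subset3I\text{ dyadic},\ \ell(J)\le\ell(I)\Big\}\le\max_{3I}|F|.$$

A *list* in $Q$ is a finite collection of objects, each attached to a dyadic cube $J\subset Q$. Its *mass* is the sum of the $|J|$, with multiplicity.

The constant $C$ may change from line to line. The parameter $M$ is always at least $2$, so $M^C$ absorbs constant factors. Constants never depend on $p$ unless this is stated.

### Dictionaries

**Definition.** Let $Q$ be a dyadic cube, let $\mathcal A$ be a family of functions bounded by $1$ on $3Q$, and let $|f|\le1$. An *$(M,C_0)$-dictionary* for $(\mathcal A,f,Q)$ consists of

- a set $E\subset Q$ with $|E|\le|Q|/M$, and
- a list in $Q$ of pairs $(J,b)$ with $|b|\le1$, of mass at most $M^{C_0}|Q|$,

with the following property. For each $a\in\mathcal A$ and $x\in Q\setminus E$, the set $\{1,\dots,k(Q)\}$ can be partitioned into at most $C_0\log M$ *free* scales and at most $C_0$ intervals. For each of these intervals $S$, some pair $(J,b)$ in the list satisfies
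$$I_k(x)\subset J\quad\text{and}\quad\|(a-b)f\|_{I_k(x)}\le1/M\qquad\text{for all }k\in S.$$
We say that $(J,b)$ *serves* the scales in $S$.

### Kernels

Fix $r>2$. Let $\kappa_{k,R}$, for $k\ge1$ and $2^{k-1}\le R\le2^k$, be functions on $\mathbb Z^n$ with $\kappa_{k,2^{k-1}}=0$. Put
$$\omega_{k,R,j}(y)=\max_{|h|_\infty\le2^j}|\kappa_{k,R}(y+h)-\kappa_{k,R}(y)|.$$
We assume:

- **(K1)** $\kappa_{k,R}(y)=0$ for $|y|>2^k$, and $V^1_R(\kappa_{k,R}(y))\lesssim2^{-kn}$ for all $y$;
- **(K2)** $\sum_y\kappa_{k,R}(y)=0$;
- **(K3)** $\sum_y\omega_{k,R,j}(y)\lesssim2^{j-k}$ for $0\le j\le k$.

Write $\kappa_k=\kappa_{k,2^k}$ and $v_kF(x)=V^2_R(\kappa_{k,R}*F(x))$. The latter depends only on the values of $F$ on $3I_k(x)$. For an interval of scales $S=[k_1,k_2]$ and a sequence $\mathbf F=(F_k)$, let
$$V_S\mathbf F(x)=V^r_{k_1-1\le l\le k_2}\Big(\sum_{k=k_1}^l\kappa_k*F_k(x)\Big)+\Big(\sum_{k\in S}v_kF_k(x)^2\Big)^{1/2}.$$
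A single function $F$ is regarded as a constant sequence. The quantity $V_S\mathbf F(x)$ is a seminorm in $\mathbf F$. It is monotone in $S$ and subadditive when $S$ is partitioned into intervals. Also $V_{\{k\}}\mathbf F\le2v_kF_k$.

**Theorem 2.1.** *Let $\mathcal A$ be a family of functions on $\mathbb Z^n$ bounded by $1$. Suppose there is $C_0$ such that $(\mathcal A,f,Q)$ has an $(M,C_0)$-dictionary for all $|f|\le1$, all $Q$ and all $M\ge2$. Then, uniformly in $k_0$, the operator*
$$\mathcal Vf=\sup_{a\in\mathcal A}V_{[1,k_0]}(af)$$
*is bounded on $\ell^p$ for $1<p<\infty$. Moreover $\|\mathcal Vf\|_{p,\infty}\lesssim p'\|f\|_p$ for $1<p\le2$.*

**Corollary 2.2.** *If in addition $\mathcal A$ is invariant under the maps $a\mapsto a(x-\cdot)$, then it is a Carleson family.*

*Proof.* By invariance we may replace $T_R^af$ by $K_R*(af)$ and $A_R^af$ by $\mu_R*(af)$.

Let $c_R=\sum_yK_R(y)$ and $\tilde K_R=K_R-c_R\mu_R$. For $2^{k-1}\le R\le2^k$, the difference $c_R-c_{2^{k-1}}$ equals the corresponding integral of $K$ up to $O(2^{-k})$. So $c_R$ is bounded. Its $1$-variation on each dyadic block is $O(1)$.

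A shell of radius $O(2^k)$ and width $O(2^j)$, with $0\le j\le k$, contains $O(2^{j+k(n-1)})$ lattice points. It follows that both $\mu_R-\mu_{2^{k-1}}$ and $\tilde K_R-\tilde K_{2^{k-1}}$ satisfy (K1)–(K3).

Splitting increments at powers of $2$ bounds the $r$-variation over $1\le R\le2^{k_0}$ by $CV_{[1,k_0]}$. Thus Theorem 2.1 controls $V^r_R(\mu_R*(af))$ and $V^r_R(\tilde K_R*(af))$. The maximal estimate follows, because $\tilde K_1*(af)$ and $c_R\mu_R*(af)$ are $O(\mathcal M_1f)$.

If $K$ is cancellative, then $c_R$ has oscillation $O(2^{-k})$ on the $k$-th block, hence $2$-variation $O(2^{-k/2})$ there. So $V^r_R(c_R)\lesssim1$, and
$$V^r_R(c_R\mu_R*(af))\lesssim\mathcal M_1f+V^r_R(\mu_R*(af)).\qquad\square$$

## 3. Estimates for one function

**Lemma 3.1.** *Let $I=I_k(x)$.*

*(a) If $|F|\le1$, then $v_kF(x)\lesssim\|F\|_I^{1/(2n+2)}$.*

*(b) If $x'\in I_j(x)$, $j\le k$ and $1<p\le\infty$, then*
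$$V^2_R\big(\kappa_{k,R}*F(x)-\kappa_{k,R}*F(x')\big)\lesssim2^{(j-k)/(2p')}\langle F\rangle_{p,I}.$$

*(c) For all $l\in\mathbb Z$ and all $S$, we have $\|V_S((\Delta_{k+l}F)_k)\|_2\lesssim2^{-|l|/8}\|F\|_2$.*

*Proof.* We use repeatedly that
$$V^2_R(u_R)^2\le2\sup_R|u_R|\cdot V^1_R(u_R),\qquad V^1_R(\kappa_{k,R}*F(x))\lesssim\langle F\rangle_{1,I}.\tag{3.1}$$
Let $\kappa=\kappa_{k,R}(x-\cdot)$ and $0\le j\le k$. The function $\kappa-\mathbb E_j\kappa$ is supported in $3I$. It has $\ell^1$ norm $O(2^{j-k})$ and $\ell^\infty$ norm $O(2^{-kn})$, and it vanishes if $j=0$.

(a) Take $j=\max(0,k-L)$ and write $\kappa=(\kappa-\mathbb E_j\kappa)+\mathbb E_j\kappa$. This gives
$$|\kappa_{k,R}*F(x)|\lesssim2^{-L}+2^{nL}\|F\|_I.$$
Optimize in $L\ge0$ and use (3.1).

(b) The difference of the two kernels has $\ell^1$ norm $O(2^{j-k})$ and $\ell^\infty$ norm $O(2^{-kn})$. Use Hölder's inequality and (3.1).

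(c) We first show that
$$\|v_k\Delta_jF\|_2\lesssim2^{-|j-k|/4}\|\Delta_jF\|_2.\tag{3.2}$$
If $j\le k$, we may replace $\kappa$ by $\kappa-\mathbb E_j\kappa$. Cauchy–Schwarz and (3.1) then give $v_k\Delta_jF(x)\lesssim2^{(j-k)/4}\langle\Delta_jF\rangle_{2,I}$.

If $j>k$, then (K2) shows that $v_k\Delta_jF(x)=0$ when $3I_k(x)\subset I_{j-1}(x)$. This inclusion fails for a proportion $O(2^{k-j})$ of each cube of side $2^{j-1}$. In all cases $v_k\Delta_jF(x)\lesssim\langle\Delta_jF\rangle_{2,I_{j-1}(x)}$. Squaring and summing over $x$ proves (3.2).

Apply (3.2) also to the adjoint kernels and take a geometric mean. This gives
$$\|\Delta_{k+i}(\kappa_k*\Delta_{k+l}F)\|_2\lesssim2^{-(|i|+|l|)/8}\|\Delta_{k+l}F\|_2.$$
For fixed $i$ and $l$, the functions on the left are martingale differences in $k$. Lépingle's inequality [Lep] states that $\|V^r_j(\mathbb E_ju)\|_2\lesssim_r\|u\|_2$. So the $r$-variation of their partial sums has $\ell^2$ norm $O(2^{-(|i|+|l|)/8}\|F\|_2)$. Summing in $i$ bounds the first term of $V_S$, and (3.2) bounds the second. $\square$

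For $0<\sigma\le1$ and $x\in Q$, define
$$W^\sigma_QF(x)=\sup\big\{V_SF(x):S\subset[1,k(Q)]\text{ an interval},\ \|F\|_{I_k(x)}\le\sigma\text{ for all }k\in S\big\}.$$
The empty interval contributes $0$. From now on $c=1/(32n)$.

**Proposition 3.2.** *If $|F|\le1$, then for every integer $\lambda\ge0$,*
$$|\{x\in Q:W_Q^\sigma F(x)>C\lambda\sigma^c\}|\le2^{-\lambda}|Q|.$$

*Proof.* Write $W_Q=W^\sigma_QF$.

**Step 1: $\|W_Q\|_{\ell^2(Q)}\lesssim\sigma^c|Q|^{1/2}$.** We may assume that $F$ is supported in $3Q$. Put
$$L=\Big\lceil\frac1{4n}\log_2\frac1\sigma\Big\rceil,\qquad\rho=2^{(2L+1)n}\sigma\lesssim\sigma^{1/2}.$$
Consider the dyadic cubes $J\subset3Q$ with $2\le\ell(J)\le\ell(Q)$. Call $J$ *low* if $|\mathbb E_{J'}F|\le\rho$ for every child $J'$ of $J$. Let
$$F^\flat=\sum_{J\text{ low}}1_J\Delta_{k(J)}F.$$

Define $\psi(z)=|z|^2$ for $|z|\le\rho$, and $\psi(z)=2\rho|z|-\rho^2$ otherwise. This function is convex on $\mathbb C$, and $0\le\psi(z)\le2\rho|z|$. Hence
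$$\sum_{J'\text{ child of }J}|J'|\psi(\mathbb E_{J'}F)-|J|\psi(\mathbb E_JF)$$
is nonnegative for every $J$. It equals $\|1_J\Delta_{k(J)}F\|_2^2$ when $J$ is low. The sum over all $J$ telescopes, so
$$\|F^\flat\|_2^2\le\sum_y\psi(F(y))\le2\rho|3Q|.$$

Let $S=[k_1,k_2]$ be admissible in the definition of $W_Q(x)$. Suppose $k_1\le k\le k_2-L$ and $|l|\le L$. A dyadic cube of side $2^{k+l}\ge2$ that meets $3I_k(x)$ lies in $3I_{k+L}(x)$. It is low, because $\|F\|_{I_{k+L}(x)}\le\sigma$. Thus $\Delta_{k+l}F=\Delta_{k+l}F^\flat$ on $3I_k(x)$.

Estimate the top $L$ scales of $S$ by Lemma 3.1(a). At the other scales expand $F=\sum_l\Delta_{k+l}F$. We obtain
$$W_Q\le CL\sigma^{1/(2n+2)}+\sum_{|l|\le L}V_{[1,k(Q)]}((\Delta_{k+l}F^\flat)_k)+\sum_{|l|>L}V_{[1,k(Q)]}((\Delta_{k+l}F)_k).$$
By Lemma 3.1(c), the $\ell^2(Q)$ norm of the right side is
$$\lesssim\big(L\sigma^{1/(2n+2)}+\rho^{1/2}+2^{-L/8}\big)|Q|^{1/2}\lesssim\sigma^c|Q|^{1/2}.$$

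**Step 2: a John–Nirenberg iteration.** Let $J\subset Q$ be dyadic and let $x,x'\in J$. The admissible intervals $S$ above the scale $k(J)$ are the same for $x$ and $x'$. For such $S$, Lemma 3.1(a) and (b) give
$$|V_SF(x)-V_SF(x')|\lesssim\sum_{k>k(J)}\min\big(\sigma^{1/(2n+2)},2^{(k(J)-k)/2}\big)\lesssim\sigma^c.$$
So there is $\beta=C\sigma^c$ such that, for all dyadic $J\subset Q$ and all $x,x'\in J$,
$$W_Q(x)\le W_J(x)+W_Q(x')+\beta,\qquad|\{W_Q>\beta\}|\le2^{-n-2}|Q|.$$

Take the maximal dyadic cubes $J\subset Q$ in which $\{W_Q>\beta\}$ has density greater than $2^{-n-1}$. They cover this set and have total measure at most $|Q|/2$. By maximality the density in each is at most $1/2$. So each contains a point $x'$ with $W_Q(x')\le\beta$, and therefore $W_Q\le W_J+2\beta$ on $J$.

Induction on $\lambda$, for all $Q$ at once, now gives $|\{W_Q>2\lambda\beta\}|\le2^{-\lambda}|Q|$. $\square$

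## 4. Chaining: proof of Theorem 2.1

**Proposition 4.1.** *Let $\mathcal A$ be as in Theorem 2.1. Let $1<p\le2$ and $0<\varepsilon\le1/2$, and suppose that $\sum_{3Q}|f|^p\le\varepsilon|Q|$. Then*
$$\sup_{a\in\mathcal A}V_{[1,k(Q)]}(af)(x)\lesssim p'\log(1/\varepsilon)$$
*for all $x\in Q$ outside a set of measure $O(\varepsilon|Q|)$.*

*Proof.* Assume that $f$ is supported in $3Q$, and write $V=V_{[1,k(Q)]}$.

**Step 1: Calderón–Zygmund decomposition.** Let $\mathcal B$ be the collection of maximal dyadic cubes $B$ with $\mathbb E_B|f|^p>1$. Then $\sum|B|\le\varepsilon|Q|$. Let $\Pi$ replace a function by its average on each $B\in\mathcal B$, and leave it unchanged elsewhere. Then $|\Pi(uf)|\le2^n\|u\|_\infty$ for every $u$.

Discard the set $\bigcup3B$. For the remaining points $x$, every $B$ that meets $3I_k(x)$ has side less than $2^k$ and lies in $3I_k(x)$. In particular, $|f|^p$ has average at most $1$ on $I_k(x)$ and on each of its neighbours. Consequently, for all $F$, $u$ and $t>0$,
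$$\|\Pi F\|_{I_k(x)}\le\|F\|_{I_k(x)},\qquad\|uf1_{|f|>t}\|_{I_k(x)}\le t^{1-p}\|u\|_\infty.\tag{4.1}$$

**Step 2: the bad part.** Let $\Omega_j$ be the union of the cubes in $\mathcal B$ of side $2^j$. Put $h=af-\Pi(af)$ and $h_j=h1_{\Omega_j}$. On each $B$, the function $h$ has sum zero and $\ell^1$ norm $O(|B|)$. At scale $k$ only the indices $j<k$ contribute, and
$$|\kappa_{k,R}*h_j(x)|\lesssim\omega_{k,R,j}*1_{\Omega_j}(x)\lesssim2^{j-k},\qquad V^1_R(\kappa_{k,R}*h_j(x))\lesssim\langle1_{\Omega_j}\rangle_{1,I_k(x)}.$$
By (3.1) and Cauchy–Schwarz in $j$, we get $Vh(x)\lesssim G_1(x)+G_2(x)^{1/2}$, where
$$G_1=\sum_{j<k}\omega_{k,2^k,j}*1_{\Omega_j},\qquad G_2(x)=\sum_{j<k}2^{(j-k)/2}\langle1_{\Omega_j}\rangle_{1,I_k(x)}.$$
These two functions do not depend on $a$, and their $\ell^1$ norms are $O(\varepsilon|Q|)$. After discarding $\{G_1+G_2>1\}$, we have $Vh(x)\lesssim1$ for every $a$.

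**Step 3: dictionaries.** For $\nu\ge0$ put
$$\sigma_\nu=2^{-\nu}\varepsilon,\qquad t_\nu=\sigma_\nu^{-1/(p-1)},\qquad M_\nu=\sigma_\nu^{-p'}.$$
Take an $(M_\nu,C_0)$-dictionary $\mathcal L_\nu$ for the function $t_\nu^{-1}f1_{|f|\le t_\nu}$, and discard its exceptional set.

Also discard the set $E'_\nu$ of points lying in more than $M_\nu^{C_0+1}$ cubes of $\mathcal L_\nu$, counted with multiplicity. It has measure at most $|Q|/M_\nu$. Delete from $\mathcal L_\nu$ all pairs with $J\subset E'_\nu$. No remaining point uses these pairs.

The remaining cubes have overlap at most $M_\nu^{C_0+1}$ everywhere. Indeed, the smallest one containing a given point also contains a point outside $E_\nu'$, and the others contain it. Finally, let $\mathcal L_{-1}=\{(Q,0)\}$.

Fix $a$ and a remaining point $x$. Let $b_{\nu,k}$ be the function from $\mathcal L_\nu$ that serves the scale $k$. If $k$ is free at level $\nu$, put $b_{\nu,k}=a$. Put $b_{-1,k}=0$. By (4.1), for $\nu\ge0$,
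$$\|\Pi((a-b_{\nu,k})f)\|_{I_k(x)}\le t_\nu/M_\nu+2t_\nu^{1-p}=3\sigma_\nu.$$
In particular $\Pi(b_{\nu,k}f)\to\Pi(af)$ pointwise on $3I_k(x)$ as $\nu\to\infty$. So the functions
$$F_{\nu,k}=2^{-n-3}\,\Pi((b_{\nu,k}-b_{\nu-1,k})f)$$
satisfy
$$|F_{\nu,k}|\le1,\qquad\|F_{\nu,k}\|_{I_k(x)}\le2^{-\nu},\qquad V(\Pi(af))(x)\lesssim\sum_{\nu\ge0}V((F_{\nu,k})_k)(x).\tag{4.2}$$

**Step 4: the union bound.** Consider all $(J,b)\in\mathcal L_\nu$ and $(J',b')\in\mathcal L_{\nu-1}$ with $J\cap J'\neq\emptyset$. Each $J\cap J'$ is a dyadic cube, and $\sum|J\cap J'|\le M_\nu^{2C_0+2}|Q|$.

Apply Proposition 3.2 to each such pair, with $\lambda=\lceil(2C_0+3)\log_2M_\nu\rceil$. After discarding a set of measure at most $|Q|/M_\nu$, we have
$$W^{2^{-\nu}}_{J\cap J'}\big(2^{-n-3}\Pi((b-b')f)\big)\lesssim2^{-c\nu}\log M_\nu\quad\text{on }J\cap J'\tag{4.3}$$
for all the pairs at once. None of the discarded sets depends on $a$. Their total measure is $O(\varepsilon|Q|)$.

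Now consider the $\nu$-th term in (4.2). There are $O(\log M_\nu)$ scales that are free at level $\nu$ or $\nu-1$. Each contributes $O(2^{-c\nu})$, by Lemma 3.1(a). The other scales form $O(1)$ intervals on which both serving pairs are constant. Each of these intervals is controlled by (4.3). Therefore
$$V(\Pi(af))(x)\lesssim\sum_{\nu\ge0}2^{-c\nu}\log M_\nu\lesssim p'\log(1/\varepsilon).\qquad\square$$

*Proof of Theorem 2.1.* It suffices to treat finitely supported $f$. Then $\mathcal Vf$ is bounded and finitely supported.

Let $1<p\le2$ and $\lambda>0$. Partition $\{\mathcal Vf>\lambda\}$ into its maximal dyadic cubes $Q$. The parent of each $Q$ contains a point $x'$ with $\mathcal Vf(x')\le\lambda$.

Suppose that $\mathcal M_pf\le\gamma\lambda/p'$ at some point of $Q$. Compare $x\in Q$ with $x'$, using Lemma 3.1(b). The scales above $k(Q)$ contribute to $\mathcal Vf(x)$ at most
$$\lambda+C\sum_{i\ge0}2^{-i/(2p')}\gamma\lambda/p'\le\lambda+C\gamma\lambda.$$
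Next apply Proposition 4.1 to $\varepsilon p'f/(\gamma\lambda)$. The other scales contribute at most $C\gamma\lambda\varepsilon^{-1}\log(1/\varepsilon)$, outside a set of measure $C\varepsilon|Q|$.

Choosing $\gamma$ small in terms of $\varepsilon$, independently of $p$, we obtain
$$|\{\mathcal Vf>2\lambda\}|\le C\varepsilon|\{\mathcal Vf>\lambda\}|+|\{\mathcal M_pf>\gamma\lambda/p'\}|.$$
With $C\varepsilon\le1/8$ this gives
$$\|\mathcal Vf\|_{p,\infty}\lesssim p'\|\mathcal M_pf\|_{p,\infty}\lesssim p'\|f\|_p.$$
For $p<p_1<\infty$, the choice $C\varepsilon\le2^{-p_1-1}$ gives $\|\mathcal Vf\|_{p_1}\lesssim_{p,p_1}\|f\|_{p_1}$. $\square$

## 5. Greedy selection and the proof of Theorem A

The next lemma holds for an arbitrary family of bounded functions.

**Lemma 5.1.** *Let $\mathcal U$ be a family of functions bounded by $1$ on $3Q$, and let $|f|\le1$. There are a set $E\subset Q$ with $|E|\le|Q|/M$ and a list in $Q$ of pairs $(Q',v)$, with $v\in\mathcal U$ and mass at most $M^C|Q|$, with the following property.*

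*Suppose that $I\subset Q$ is dyadic, $I\not\subset E$, $u\in\mathcal U$ and $\|uf\|_I>1/M$. Then some pair in the list satisfies $I\subset Q'$ and $\|u\bar v\|_I\ge M^{-C}$. Here $C$ depends only on $n$.*

*Proof.* Let $\delta=1/(2M)$, and start with the residual $\rho=f1_{3Q}$. Go through the dyadic cubes $J\subset3Q$ with $\ell(J)\le\ell(Q)$, in order of decreasing size.

At the cube $J$, repeat the following step while some $u\in\mathcal U$ has $|\mathbb E_J\rho u|>\delta$. Record the pair $(J,u)$, and replace $\rho$ by $\rho-\delta\zeta\bar u1_J$, where $\zeta=\mathbb E_J\rho u/|\mathbb E_J\rho u|$.

Each step decreases $\|\rho\|_2^2$ by at least $\delta^2|J|$. So the process stops, and the recorded pairs $(J_i,u_i)$ satisfy $\sum_i|J_i|\le\delta^{-2}|3Q|$. Let
$$E=\Big\{x\in Q:\mathcal M_1\Big(\sum_i1_{J_i}\Big)(x)>C_nM^3\Big\}.$$
For $C_n$ large, $|E|\le|Q|/M$. The list consists of all $(Q',u_i)$ with $Q'\subset Q$ dyadic, $J_i\subset3Q'$ and $\ell(J_i)\le\ell(Q')\le M\ell(J_i)$. Its mass is at most $M^C|Q|$.

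Given $I$ and $u$, choose a dyadic $J\subset3I$ with $\ell(J)\le\ell(I)$ and $|\sum_Juf|>|I|/M$. Then $|J|>|I|/M$ and $|\mathbb E_Juf|>2\delta$.

When the process left $J$, we had $|\mathbb E_J\rho u|\le\delta$, and $\rho=f-\delta\sum_{J_i\supset J}\zeta_i\bar u_i$ on $J$. Hence
$$\sum_{i:J_i\supset J}|\mathbb E_Ju\bar u_i|>1.$$
Since $I\not\subset E$, this sum has at most $C_nM^3|I|/|J|\le C_nM^4$ terms. So $\|u\bar u_i\|_I\ge C_n^{-1}M^{-5}$ for some $i$ with $J_i\supset J$. Take $Q'$ to be the dyadic cube of side $\max(\ell(I),\ell(J_i))$ that contains $I$. $\square$

We use Weyl's inequality in the following standard form; see [K1, §3 and Appendix A]. If $P=\sum_{|\alpha|\le d}\lambda_\alpha y^\alpha$ and $|\mathbb E_{y\in[1,L]^n}e(P(y))|\ge1/M$, then there is $1\le q\le M^C$ with
$$\|q\lambda_\alpha\|_{\mathbb R/\mathbb Z}\le M^CL^{-|\alpha|}\quad\text{for all }\alpha.$$
Apply this on a cube attaining $\|e(P)\|_I$. It shows that
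$$\|e(P)\|_I\ge1/M\quad\Longrightarrow\quad P=s+z/q,\quad q\le M^C,\quad\sup_{I^*}|s|\le M^C,\tag{5.1}$$
where $s$ and $z$ have degree at most $d$, and $z$ has integer coefficients.

Also, by equivalence of norms on polynomials of bounded degree,
$$\sup_{I^*}|\nabla s|\lesssim\ell(I)^{-1}\sup_{I^*}|s|.\tag{5.2}$$

*Proof of Theorem A.* By Corollary 2.2, it suffices to construct dictionaries. Apply Lemma 5.1 to $\mathcal U=\{e(P):\deg P\le d\}$, obtaining $E$ and pairs $(Q',e(P'))$. The dictionary consists of $(Q,0)$ and all pairs
$$\big(Q',\,e(P'+\theta+z/q)\big).$$
Here $\theta\in(20M)^{-1}\mathbb Z\cap[0,1]$, $q\le M^C$, and $z$ has degree at most $d$ and coefficients in $\{0,\dots,q-1\}$. The mass is at most $M^C|Q|$.

Let $a=e(P)$ and $x\in Q\setminus E$. Let $k$ be the largest scale in $[1,k(Q)]$ with $\|af\|_{I_k(x)}>1/M$. The pair $(Q,0)$ serves all larger scales, and it serves all scales if there is no such $k$.

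By Lemma 5.1 and (5.1), there is a pair $(Q',e(P'))$ with $I_k(x)\subset Q'$ and
$$P=P'+s+z/q,\qquad\sup_{I_k(x)^*}|s|\le M^C.$$
By (5.2), $s$ varies by at most $1/(20M)$ on $3I_l(x)$ whenever $l\le k-C\log M$. So a single dictionary entry $b$ satisfies $|a-b|\le1/M$ on all these nested sets. It serves all these scales $l$. The remaining $O(\log M)$ scales are declared free. $\square$

## 6. Nilsequences

Correlation with a known nilsequence does not determine a nilsequence up to finitely many choices. It does force one new algebraic relation. We iterate this observation, lowering the dimension of the unknown part each time.

### 6.1. Models

Let $U_m$ be the group of real upper unitriangular $m\times m$ matrices. Let $\Gamma_q$ be the subgroup of integer matrices congruent to the identity modulo $q$. Matrices carry the Euclidean inner product. A map $g:\mathbb Z^n\to U_m$ has *degree at most $d$* if its entries are polynomials of degree at most $d$. In this section, constants depend only on $n,m,d$.

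A subgroup $H=\exp\mathfrak h\subset U_m$ is *$M$-rational* if the Lie algebra $\mathfrak h$ is spanned by integer matrices of norm at most $M$. Then $H\cap\Gamma_q$ is a lattice in $H$.

An *$M$-character* of $H$ is a nonzero homomorphism $\eta:H\to\mathbb R$ of the form $\eta(e^X)=\langle\xi,X\rangle$, where $\xi$ is an integer matrix with $|\xi|\le M$. There are at most $M^C$ of them. By Cramer's rule, kernels of $M$-characters of $M$-rational groups are $M^C$-rational. So are intersections of two $M$-rational groups.

An *$M$-test function* on $(Q,H)$ is a function $\Phi:3Q\times H\to\mathbb C$ with $|\Phi|\le1$ such that, for some positive integer $q\le M$:

- **(T1)** $\Phi(y,h\gamma)=\Phi(y,h)$ for $\gamma\in H\cap\Gamma_q$;
- **(T2)** $|\Phi(y,e^Xh)-\Phi(y,h)|\le M|X|$ for $X\in\mathfrak h$;
- **(T3)** $|\Phi(y,h)-\Phi(y',h)|\le M|y-y'|/\ell(Q)$ for $y\equiv y'\pmod q$.

Write $\Phi[g](y)=\Phi(y,g(y))$. For a rational normal subgroup $N$ of $H$, the *mean along $N$* is
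$$\Phi_N(y,h)=\int_{N/(N\cap\Gamma_q)}\Phi(y,hu)\,du,$$
with the invariant probability measure. It does not change if $N\cap\Gamma_q$ is replaced by a smaller lattice. It is right $N$-invariant. It is again an $M$-test function: (T1) holds because conjugation by $H\cap\Gamma_q$ preserves $N\cap\Gamma_q$. By Fubini's theorem, $\Phi_N=0$ implies $\Phi_H=0$.

A *model* of type $(m,d)$ and complexity $M$ is a tuple $Z=(Q,H,N,g_0,\Phi)$ in which

- $N\lhd H$ are $M$-rational subgroups of $U_m$,
- $g_0:\mathbb Z^n\to H$ has degree at most $d$, and
- $\Phi$ is an $M$-test function on $(Q,H)$.

Its *rank* is $\dim N$, and it is attached to the cube $Q$. Put
$$\mathcal G(Z)=\{g\text{ of degree}\le d:\ g(y)\in g_0(y)N\text{ for all }y\},\qquad\mathcal A(Z)=\{\Phi[g]:g\in\mathcal G(Z)\}.$$
Thus the sequences $g\in\mathcal G(Z)$ are known modulo $N$.

### 6.2. Equidistribution

We use the quantitative Leibman theorem [GT, Theorem 8.6]. We need only the case of equal sides, which is proved in the erratum to [GT]. The terminology is that of [GT, §2].

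**Theorem (Green–Tao).** *Let $0<\delta<1/2$. Let $H/\Lambda$ be a nilmanifold with a $\delta^{-1}$-rational Mal'cev basis $(X_i)$ adapted to a filtration, and let $g:\mathbb Z^n\to H$ be polynomial for this filtration. Suppose that*
$$\Big|\mathbb E_{w\in[1,L]^n}\Theta(g(w)\Lambda)-\int\Theta\Big|>\delta\|\Theta\|_{\rm Lip}.$$
*Then there is a nonzero continuous homomorphism $\eta_0:H\to\mathbb R$, whose values $\eta_0(e^{X_i})$ are integers of size at most $\delta^{-C}$, such that*
$$\eta_0(g(w))=\sum_\alpha\lambda_\alpha\binom w\alpha,\qquad\|\lambda_\alpha\|_{\mathbb R/\mathbb Z}\le\delta^{-C}L^{-|\alpha|}.$$
*The constant $C$ depends only on $n$, $\dim H$ and the degree of the filtration.*

**Lemma 6.1.** *Let $H$ be $M$-rational, and let $\Theta$ be an $M$-test function on $(Q,H)$ with $\Theta_H=0$. Let $g:\mathbb Z^n\to H$ have degree at most $d$. Suppose that $\|\Theta[g]\|_I\ge1/M$ for a dyadic $I\subset Q$. Then there is an $M^C$-character $\eta$ such that*
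$$\eta\circ g=s+z,\qquad\sup_{I^*}|s|\le M^C,$$
*where $s$ and $z$ are polynomials of degree at most $md$, and $z$ has integer coefficients.*

*Proof.* Let $q$ be the modulus of $\Theta$, and let $U^{(j)}$ be the lower central series of $U_m$. The groups $U^{(\lceil i/d\rceil)}$, $i\ge1$, form a filtration. Every map of degree at most $d$ is polynomial for it, being a product of elementary matrices with entries of degree at most $d$.

The multiples $qE_{ab}$ of the matrix units, ordered by $b-a$, form a $q$-rational adapted Mal'cev basis for $U_m/\Gamma_q$. By [GT, Proposition A.10], the nilmanifold $H/(H\cap\Gamma_q)$ has an $M^C$-rational Mal'cev basis adapted to the induced filtration. Its elements are $M^C$-rational combinations of the $qE_{ab}$. By (T1) and (T2), each $\Theta(y,\cdot)$ has Lipschitz norm at most $M^C$ in the associated metric.

Choose a dyadic $J\subset3I$ with $\ell(J)\ge\ell(I)/M$ and $|\mathbb E_J\Theta[g]|\ge1/M$. Let $L=\max(1,\lfloor M^{-C}\ell(I)\rfloor)$, with $C$ large. Apart from a proportion at most $1/(4M)$, the cube $J$ is a disjoint union of progressions $y_0+q[1,L]^n$. By (T3), $\Theta(y,\cdot)$ varies by at most $1/(4M)$ on each. So for one such progression, and a point $y_1$ in it,
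$$\big|\mathbb E_{w\in[1,L]^n}\Theta(y_1,g(y_0+qw))\big|\ge1/(2M).$$

The Green–Tao theorem, with $\delta=M^{-C}$, gives $\eta_0(g(y_0+qw))=s_0(w)+z_0(w)$. Here $z_0$ is an integer combination of binomials, and $|s_0(w)|\le M^C$ for real $|w|\lesssim\ell(I)$. Both have degree at most $md$.

Substitute $w=(y-y_0)/q$ and multiply by $(md)!\,q^{md}$. This gives the second term integer coefficients. By Cramer's rule, multiplying by a further integer of size at most $M^C$ turns the homomorphism into an $M^C$-character. $\square$

### 6.3. Lowering the rank

**Lemma 6.2.** *Let $Z=(Q,H,N,g_0,\Phi)$ be a model of complexity $M$. Let $\Theta$ be an $M$-test function on $(Q,H)$ with $\Theta_N=0$. There is a list in $Q$, of mass at most $M^C|Q|$, of models of type $(m,C)$, complexity $M^C$ and rank less than $\dim N$, with the following property.*

*Let $g\in\mathcal G(Z)$, and let $I'\subset I\subset Q$ be dyadic cubes with*
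$$\|\Theta[g]\|_I\ge1/M,\qquad\ell(I')\le M^{-C}\ell(I).$$
*Then the list contains a model $Z'$ whose cube contains $I'$, and some $a'\in\mathcal A(Z')$ satisfies $|\Phi[g]-a'|\le1/M$ on $3I'$.*

*Proof.* We use induction on $\dim H$, for all $d$ at once. If $N$ is trivial, then $\Theta=0$ and the empty list works. This covers $\dim H=0$.

Let $M_1=M^C$ be the bound in Lemma 6.1. We construct part of the list for each $M_1$-character $\eta$. Write $H_\eta=\ker\eta$.

Choose an integer matrix $X_0\in\mathfrak h$ with $|X_0|\le M$ and $\eta(e^{X_0})\neq0$. If $\eta|_N\ne0$, choose it in the Lie algebra of $N$. Put $X=X_0/\eta(e^{X_0})$, so that $\eta(e^X)=1$ and $|X|\le M$.

**Changing variables.** Let $\Psi$ be an $M$-test function on $(Q,H)$ with modulus $q$. Let $s$ and $z$ be polynomials of degree at most $md$. Suppose that $z$ has integer coefficients, and that $|s|\le M_1$ on $(Q')^*$ for a dyadic $Q'\subset Q$. Define
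$$\Psi^{s,z}(y,h)=\Psi\big(y,e^{s(y)X}he^{z(y)X}\big),\qquad y\in3Q',\ h\in H_\eta.$$
We claim that this is an $M^C$-test function on $(Q',H_\eta)$.

Put $D=m!\,|\eta(e^{X_0})|^m$ and $q'=qD^2$. For $j\in\mathbb Z$, the matrix $e^{jX}$ has entries in $D^{-1}\mathbb Z$, and it lies in $\Gamma_q$ if $q'\mid j$. Hence $e^{-jX}\Gamma_{q'}e^{jX}\subset\Gamma_q$, which gives (T1) with modulus $q'$. It also follows that $\Psi^{s,z}(y,\cdot)$ depends on $z(y)$ only modulo $q'$.

Property (T2) holds because $\|\mathrm{Ad}(e^{s(y)X})\|\le M^C$. For (T3), note that $y\equiv y'\pmod{q'}$ implies $z(y)\equiv z(y')\pmod{q'}$. Then use (T2) and (T3) for $\Psi$, together with (5.2). This proves the claim.

If $N\subset H_\eta$ and $\Psi_N=0$, then also $(\Psi^{s,z})_N=0$. Indeed, the automorphism $u\mapsto e^{-jX}ue^{jX}$ of $N$ maps $N\cap\Gamma_{q'}$ onto a lattice contained in $N\cap\Gamma_q$.

Finally, if $\eta\circ g=s+z$, then
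$$g'=e^{-sX}ge^{-zX}\ \text{ takes values in }H_\eta,\qquad\deg g'\le C,\qquad\Psi^{s,z}[g']=\Psi[g].\tag{6.1}$$

**Case 1: $\eta|_N\neq0$.** Add to the list the models
$$\big(Q,\ H_\eta,\ N\cap H_\eta,\ g_0e^{-(\eta\circ g_0)X},\ \Phi^{\theta,z}\big).$$
Here $\theta$ ranges over the constants in $M^{-4}\mathbb Z\cap[-M_1,M_1]$, and $z$ ranges over integer polynomials of degree at most $md$, modulo $q'$. There are at most $M^C$ such models. Each has rank $\dim N-1$.

**Case 2: $\eta|_N=0$.** Call a dyadic cube $Q'\subset Q$ *$\eta$-smooth* if $\eta\circ g_0=s+z$ for some $s,z$ as above, with $|s|\le M_1$ on $(Q')^*$. The maximal $\eta$-smooth cubes are disjoint. For each of them, fix such $s$ and $z$, and form the model
$$\big(Q',\ H_\eta,\ N,\ e^{-sX}g_0e^{-zX},\ \Phi^{s,z}\big).$$
Apply the inductive hypothesis to this model and to $\Theta^{s,z}$, with $M^C$ in place of $M$. Add the resulting models to the list.

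The total mass, over all $\eta$, is at most $M^C|Q|$.

**Verification.** Let $g,I,I'$ be as in the statement. Lemma 6.1 gives an $M_1$-character $\eta$ with $\eta\circ g=s+z$ and $|s|\le M_1$ on $I^*$.

Suppose that $\eta$ is in Case 1. Then $e^{tX}\in N$ for all $t$, and $N$ is normal. So the map $g'$ in (6.1) takes values in
$$g_0N\cap H_\eta=g_0e^{-(\eta\circ g_0)X}(N\cap H_\eta).$$
By (5.2) and the bound on $\ell(I')$, one of the allowed constants $\theta$ satisfies $|s-\theta|\le M^{-3}$ on $3I'$. By (T2),
$$|\Phi[g]-\Phi^{\theta,z}[g']|\le M|X|M^{-3}\le1/M\quad\text{on }3I'.$$

Suppose that $\eta$ is in Case 2. Then $\eta\circ g=\eta\circ g_0$. So $I$ is $\eta$-smooth, and it lies in a maximal $\eta$-smooth cube $Q'$. Define $g'$ by (6.1), using the polynomials $s,z$ fixed for $Q'$. Since $N$ is normal, $g'$ belongs to the model attached to $Q'$. Also $\Theta^{s,z}[g']=\Theta[g]$ and $\Phi^{s,z}[g']=\Phi[g]$ on $3Q'$. The inductive hypothesis gives the conclusion. $\square$

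### 6.4. Dictionaries for models

**Proposition 6.3.** *Let $Z=(Q,H,N,g_0,\Phi)$ be a model of complexity $M$, and let $|f|\le1$. Then $(\mathcal A(Z),f,Q)$ has an $(M,C)$-dictionary.*

*Proof.* We use induction on the rank, for all types at once. The type grows at each step, but the number of steps is at most the initial rank.

In rank $0$, the family consists of the single function $\Phi[g_0]$, and the pair $(Q,\Phi[g_0])$ serves all scales.

In positive rank, put $b=\Phi_N[g_0]$ and $\Psi=(\Phi-\Phi_N)/2$. Then $\Psi_N=0$, and
$$\Phi[g]-b=2\Psi[g]\qquad(g\in\mathcal G(Z)).$$
Apply Lemma 5.1, with parameter $2M$, to $\mathcal U=\{\Psi[g]:g\in\mathcal G(Z)\}$. We obtain a set $E_0$ with $|E_0|\le|Q|/(2M)$, and pairs $(Q',\Psi[g_1])$. Choose $M_1=M^C\ge2M$ so that the correlation provided by that lemma is at least $1/M_1$.

For each pair, embed $H\times H$ block diagonally in $U_{2m}$. Consider the model
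$$\big(Q',\ H\times H,\ N\times\{1\},\ (g_0,g_1),\ (y,h,h')\mapsto\Phi(y,h)\big)$$
and the test function
$$\Theta(y,h,h')=\Psi(y,h)\overline{\Psi(y,h')}.$$
The function $\Theta$ has mean zero along $N\times\{1\}$. Apply Lemma 6.2 with parameter $M_1$.

Taking all pairs together, we obtain a list of models of smaller rank. They have complexity $M_2$ and total mass at most $M_2|Q|$, where $M_2=M^C$. Apply the inductive hypothesis to each of them, with parameter $2MM_2$.

Our dictionary is the union of the resulting lists, together with $(Q,b)$. Its mass is at most $M^C|Q|$. Its exceptional set $E$ is the union of $E_0$ and all the new exceptional sets. Thus
$$|E|\le\frac{|Q|}{2M}+\frac{M_2|Q|}{2MM_2}=\frac{|Q|}M.$$

Let $a=\Phi[g]\in\mathcal A(Z)$ and $x\in Q\setminus E$. Let $k$ be the largest scale in $[1,k(Q)]$ with $\|(a-b)f\|_{I_k(x)}>1/M$. The pair $(Q,b)$ serves all larger scales, and it serves all scales if there is no such $k$.

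Put $k'=k-\lceil C\log M\rceil$, with $C$ large, and declare the scales in $(k',k]$ free. If $k'<1$, we are done.

Otherwise, Lemma 5.1 gives a pair $(Q',\Psi[g_1])$ with $I_k(x)\subset Q'$ and
$$\|\Theta[(g,g_1)]\|_{I_k(x)}=\big\|\Psi[g]\overline{\Psi[g_1]}\big\|_{I_k(x)}\ge1/M_1.$$
Lemma 6.2 then gives one of our models $Z'$ of smaller rank, whose cube contains $I_{k'}(x)$. It also gives $a'\in\mathcal A(Z')$ with $|a-a'|\le1/(2M)$ on $3I_{k'}(x)$.

Take the partition of scales that the dictionary of $Z'$ assigns to $a'$ and $x$, and restrict it to $[1,k']$. Its pairs serve $a$ with error at most $1/(2M)+1/(2MM_2)\le1/M$. We have added one interval and $O(\log M)$ free scales, which closes the induction. $\square$

*Proof of Theorem B.* By Mal'cev's theory [CG, Chapter 5], $\log\Gamma$ spans a rational form of the Lie algebra of $G$, and it contains an additive lattice of that form. By Ado's theorem for nilpotent Lie algebras, the form embeds in the strictly upper triangular rational matrices. This identifies $G$ with a rational subgroup of some $U_m$.

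The entries of $\log\gamma$ are multiples of $q_0$ whenever $\gamma\in\Gamma_{m!q_0}$. Hence $G\cap\Gamma_q\subset\Gamma$ for some $q$. Since $G/\Gamma$ is compact, $\Phi(y,h)=\varphi(h\Gamma)$ is an $M_0$-test function on every $(Q,G)$, with $M_0$ independent of $\varphi$ and $Q$.

On $3Q$, our family is therefore contained in $\mathcal A(Z)$ for the model $Z=(Q,G,G,1,\Phi)$ of type $(m,md)$. Apply Proposition 6.3 with parameter $\max(M,M_0)$, and then Corollary 2.2. This proves the first assertion.

For the second, use a partition of unity and Fourier series in charts. They give fixed functions $\varphi_1,\varphi_2,\dots$, bounded by $1$ and $1$-Lipschitz, such that for large $k$ every $\varphi\in C^k(G/\Gamma)$ has an expansion
$$\varphi=\sum_jc_j\varphi_j,\qquad|c_j|\lesssim j^{-4}\|\varphi\|_{C^k}.\tag{6.2}$$
Let $\mathcal C_j$ be any one of the three operators for $\varphi_j$. The corresponding operator for the union is $O(\sum_jj^{-4}\mathcal C_jf)$. The strong bounds follow from the triangle inequality. The weak bounds follow from the inclusion
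$$\Big\{\sum_jj^{-4}\mathcal C_jf>2\lambda\Big\}\subset\bigcup_j\{\mathcal C_jf>j^2\lambda\}.\qquad\square$$

## 7. Proofs of the corollaries

*Proof of Corollary C.* Fix $G/\Gamma$, $d$ and one of the functions $\varphi_j$ in (6.2). For bounded $R$, the sums depend continuously on $g$. So the supremum over $g\in\mathrm{Poly}_d(G)$ may be taken over a countable set.

By Calderón's transference principle [Cal] and Theorem B, the supremum over $g$ of the $3$-variation in $R$ of either sum is a function $h_j$ with $\|h_j\|_{L^p(X)}\lesssim_p\|f\|_{L^p(X)}$. Hence $\sum_jj^{-4}h_j$ is finite almost everywhere.

At every such point, (6.2) shows that the sums have finite $3$-variation for every smooth $\varphi$ and every $g\in\mathrm{Poly}_d(G)$. So they converge.

Finally, there are only countably many degrees $d$. There are also only countably many nilmanifolds up to isomorphism, because $G/\Gamma$ is determined by the finitely presented group $\Gamma$. $\square$

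*Proof of Corollary D.* For $h>0$, the kernel $h^nK(h\,\cdot)$ satisfies (1.2). Let $f\in C_c(\mathbb R^n)$, and restrict the supremum to finitely many triples $(P,R,R')$.

Apply Theorem A on each coset of $h\mathbb Z^n$, and integrate over the cosets. For small $h$, this gives the stated weak bound for the maximum of the Riemann sums
$$\Big|h^n\sum_{y\in h\mathbb Z^n,\ R<|y|\le R'}f(x-y)K(y)e(P(y))\Big|,$$
uniformly in $h$. Let $h\to0$ and apply Fatou's lemma. Density extends the bound to all $f\in L^p$. Monotone convergence over a countable dense set of triples then gives the full supremum. $\square$
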